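\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Prob}{\operatorname{Prob}}

\begin{document}
\title[Mean field limits from arbitrary configurations]{Mean field limits of point vortices and Slater determinants from arbitrary initial configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that positive point vortices converge to the 2D Euler equation whenever their initial empirical measures converge weakly to a bounded density. Nothing is assumed about the energy, separation or randomness of the vortices. For Lipschitz solutions, a local law propagates down to the microscopic scale $N^{-1/2}$. The method also shows that Yudovich solutions on the torus are unique among weak solutions with vorticity bounded from below. We then settle the deterministic form of Berman's conjecture on the Hamiltonian dynamics of Slater determinants. It holds on the Riemann sphere, but has counterexamples in every dimension, even when the initial energies converge. For independent random data it holds on every compact Riemann surface.
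\end{abstract}
\maketitle

\section{Introduction}

This work concerns the passage from Hamiltonian particle dynamics to fluid equations in Onsager's point vortex model and in its complex-geometric generalization, introduced by Berman \cite{B1}. According to \cite[Conjecture 7.2]{B1}, if the empirical measure of the particles converges at time zero, then it converges at all later times, towards a solution of the complex Euler--Monge--Amp\`ere equation. On the Riemann sphere this is a question about point vortices. The available convergence theorems need microscopic information about the initial configuration: a grid structure, a minimal distance, convergence of the energy, or randomness. We show that for point vortices no such information is needed, and that for general Slater determinants even convergence of the energy is not enough.

\subsection{Setup}

Denote by $\mathcal P(X)$ the space of probability measures on a Riemannian manifold $X$, and set $\delta_N(\boldsymbol x):=N^{-1}\sum_i\delta_{x_i}$ for $\boldsymbol x\in X^N$. The weak topology is metrized by
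\[
W(\mu,\mu'):=\sup\{\langle\psi,\mu-\mu'\rangle:\ |\psi|\le1,\ |\nabla\psi|\le1\}.
\]
We write $W_\infty(\mu,\mu')\le\ell$ if some coupling of $\mu$ and $\mu'$ is supported in $\{d(x,y)\le\ell\}$. Balls are closed, and $dd^c:=\frac{i}{2\pi}\partial\bar\partial$.

\subsubsection{Slater determinants}

Let $L$ be an ample line bundle on a compact complex manifold $(X,J)$ of dimension $n$. Fix a smooth metric on $L$ with curvature form $\theta$, and a K\"ahler form $\omega_X\in c_1(L)$ with normalized volume form $dV$. Given an orthonormal basis $s_1,\dots,s_N$ of $H^0(X,kL)$, put
\[
\Psi(\boldsymbol x):=\det(s_i(x_j)),\qquad E^{(N)}:=-\frac1{kN}\log\|\Psi\|^2.
\]
As $k\to\infty$, the functions $E^{(N)}$ Gamma-converge to the pluricomplex energy $E$, normalized by $\inf E=0$ (see \cite{B2} and \cite[Section 1.1]{B1}). This means that $\liminf E^{(N)}(\boldsymbol x)\ge E(\mu)$ whenever $\delta_N(\boldsymbol x)\to\mu$, and that $E^{(N)}(\boldsymbol x)\to E(\mu)$ for some such sequence.

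The Hamiltonian flow of $E^{(N)}$ for the symplectic form $N^{-1}\sum_i\omega_X(x_i)$ is
\begin{equation}\label{flow}
\dot x_i=k^{-1}J\nabla_{x_i}\log\|\Psi\|^2.
\end{equation}
It is defined for all times on $\{\Psi\ne0\}$, where initial configurations will always be taken. Its conjectural limit is the \emph{complex Euler--Monge--Amp\`ere equation}
\begin{equation}\label{ema}
\partial_t\rho_t+\nabla\cdot(\rho_tJ\nabla u_t)=0,\qquad (\theta+dd^cu_t)^n=\operatorname{vol}(L)\,\rho_t\,dV,
\end{equation}
where $u_t$ is $\theta$-plurisubharmonic. By a \emph{solution} of \eqref{ema} on $[0,T]$ we mean a weakly continuous, uniformly bounded family of probability densities satisfying it in the sense of distributions.

\subsubsection{Point vortices}

Let $X$ be a compact Riemann surface with a K\"ahler form $\omega_X$ and normalized area form $dV$. Let $G$ be a symmetric Green function, $dd^c_xG(x,y)=\delta_y-\theta$, where $\theta$ is any smooth real two-form of integral one. We also allow $X$ to be the Euclidean plane, with Lebesgue measure $dV$ and $G=\log|x-y|^2$. Set $K(x,y):=J\nabla_xG(x,y)$. The \emph{point vortex system} with intensities $m_i>0$, $\sum m_i=1$, is
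\begin{equation}\label{pv}
\dot x_i=\sum_{j\ne i}m_jK(x_i,x_j).
\end{equation}
For distinct initial points its solutions are global, by conservation of the energy and, in the plane, of the moment of inertia.

A \emph{test function} is a smooth function which is bounded together with all its derivatives. For such a function $\psi$ put
\[
H_\psi(x,y):=\tfrac12\big(\nabla\psi(x)\cdot K(x,y)+\nabla\psi(y)\cdot K(y,x)\big)\quad(x\ne y),\qquad H_\psi(x,x):=0.
\]
This kernel is bounded (Lemma \ref{kernel}). Following \cite{De,Sc1,Po}, a weakly continuous curve $\mu_t$ in $\mathcal P(X)$ is called a \emph{weak solution} of the Euler equation if, for all test functions,
\begin{equation}\label{weak}
\langle\psi,\mu_t\rangle-\langle\psi,\mu_0\rangle=\int_0^t\!\iint H_\psi\,d\mu_s\,d\mu_s\,ds.
\end{equation}
If $x_i(t)$ solves \eqref{pv}, then $\sum m_i\delta_{x_i(t)}$ is a weak solution. For bounded densities, \eqref{weak} is the usual vorticity equation, that is, \eqref{ema} with $n=1$ and $\operatorname{vol}(L)=1$.

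\subsection{Main results for point vortices}

Define the \emph{density of $\mu$ at scale $\ell$} by
\[
D_\ell(\mu):=\sup_{x\in X}\ell^{-2}\mu(B(x,\ell)).
\]
Our main result says that a bound on the density at a single scale propagates in time and implies stability, whatever the measure looks like below that scale.

\begin{thm}\label{main}
There are constants $C$ and $\Lambda$, depending only on $(X,\omega_X,G)$, with the following property. Let $\mu_t$ and $\mu'_t$ be weak solutions on $[0,T]$, let $M\ge1$ and $\ell\in\,]0,1]$, and set
\[
\lambda_t:=\ell^{\,\exp(-\Lambda Mt)}.
\]
\begin{itemize}
\item If $D_\ell(\mu_0)\le M$, then $D_{\lambda_t}(\mu_t)\le CM$.
\item If moreover $D_\ell(\mu_0')\le M$ and $W(\mu_0,\mu_0')\le\ell$, then $W(\mu_t,\mu_t')\le C\lambda_t$.
\end{itemize}
\end{thm}

\begin{cor}\label{mfl}
Let $\rho_0\le M$ be a probability density, where $M\ge1$. There is exactly one weak solution with initial value $\rho_0dV$. It has bounded density, and is thus the Yudovich solution $\rho_tdV$. Every weak solution $\mu_t$ satisfies
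\begin{equation}\label{holder}
W(\mu_t,\rho_tdV)\le C\,W(\mu_0,\rho_0dV)^{\frac13\exp(-CMt)}.
\end{equation}
In particular, for any sequence of solutions of \eqref{pv},
\[
\sum m_i\delta_{x_i(0)}\to\rho_0dV\quad\Longrightarrow\quad\sum m_i\delta_{x_i(t)}\to\rho_tdV\ \text{ locally uniformly in }t.
\]
\end{cor}

In terms of the velocity this gives a one-sided version of Yudovich's uniqueness theorem \cite{Yu}.

\begin{cor}\label{onesided}
Let $v\in L^\infty([0,T];L^2)$ be a distributional solution of the incompressible Euler equations on $\R^2/\Z^2$ with bounded initial vorticity. If $\operatorname{curl}v\ge-A$ as a distribution, for some constant $A$, then $v$ is the Yudovich solution.
\end{cor}

When the limit is Lipschitz continuous, the scale grows only exponentially in time and the convergence can be localized.

\begin{thm}\label{local}
Given $\alpha\in\,]\frac12,1[$, there are $C$ and $\Lambda$, depending only on $(X,\omega_X,G,\alpha)$, with the following property. Let $\mu_t$ and $\rho_tdV$ be weak solutions on $[0,T]$ such that $\rho_t+|\nabla\rho_t|\le M$, where $M\ge1$, and $W_\infty(\mu_0,\rho_0dV)\le\ell$, where $\ell>0$. As long as $\ell_t:=e^{\Lambda Mt}\ell\le1$,
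\[
D_{\ell_t}(\mu_t)\le CM,\qquad W(\mu_t,\rho_tdV)\le CM\ell_t^\alpha.
\]
Moreover, for every $r\in[\ell_t,1]$ and every $\psi$ supported in a ball of radius $r$ with $|\psi|\le1$ and $|\nabla\psi|\le1/r$,
\begin{equation}\label{locallaw}
r^{-2}\,|\langle\psi,\mu_t-\rho_tdV\rangle|\le CM(\ell_t/r)^\alpha.
\end{equation}
\end{thm}

For example, suppose that $\rho_0dV$ is divided into $N$ cells of equal mass and diameter $O(N^{-1/2})$, and place one vortex anywhere in each cell. On $[0,T]$ every disc of radius $N^{-1/2}$ then contains a bounded number of vortices, and the Euler equation describes their distribution at every scale $r\gg N^{-1/2}$. This range of scales is optimal.

\subsection{Main results for Slater determinants}

The formulation in \cite{B1} leaves the mode of convergence to be specified. There are three natural hypotheses at time zero: weak convergence, weak convergence together with convergence of the energy, and independent random points.

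\begin{thm}\label{curves}
Assume that $n=1$ and let $\boldsymbol x(t)$ solve \eqref{flow}.
\begin{enumerate}
\item Let $X=\PP^1$. If $\delta_N(\boldsymbol x(0))\to\rho_0dV$ with $\rho_0\in L^\infty$, then $\delta_N(\boldsymbol x(t))\to\rho_tdV$ locally uniformly in $t$, where $\rho_t$ is the unique solution of \eqref{ema} starting at $\rho_0$.
\item Let $X$ have any genus and let $\rho_t$ be a smooth positive solution of \eqref{ema} on $[0,T]$. If the points $x_i(0)$ are independent with law $\rho_0dV$, then $\delta_N(\boldsymbol x(t))\to\rho_tdV$ in probability for every $t\in[0,T]$.
\end{enumerate}
\end{thm}

\begin{thm}\label{counter}
There are data $(\theta,\omega_X)$ with $\theta>0$, a smooth density $\rho_0>0$ and solutions of \eqref{flow} with $\delta_N(\boldsymbol x(0))\to\rho_0dV$, in each of the following situations.
\begin{enumerate}
\item $X=\C/\Z[i]\times Y$, where $Y$ is any given projective manifold, possibly a point. The energies $E^{(N)}(\boldsymbol x(0))$ converge to $E(\rho_0dV)$, but no subsequence of $\delta_N(\boldsymbol x(t))$ converges to a solution of \eqref{ema} on any interval $[0,T]$ with $T>0$.
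\item $X=\PP^1\times\PP^1$. For all $t$ we have $\delta_N(\boldsymbol x(t))\to\rho_0dV$, but $\rho_0$ is not a stationary solution of \eqref{ema}.
\end{enumerate}
\end{thm}

The case of independent random points for $n\ge2$ is not settled here. Proposition \ref{rare} points to a difficulty: already on an elliptic curve the probability of a macroscopic deviation can be at least $cN^{-2}$. On $\PP^1$ it is exponentially small, by \eqref{holder} and Sanov's theorem.

\subsection{Relations to previous results}

\subsubsection{Mean field limits}

Convergence of the point vortex method was proved by Goodman, Hou and Lowengrub \cite{GHL} for smooth solutions and vortices starting on a grid. Schochet \cite{Sc2} used \eqref{weak} to obtain subsequential convergence to weak solutions, which leaves the problem of identifying the limit. Hauray \cite{Ha} proved a $W_\infty$-estimate under a lower bound on the minimal distance between the vortices. The modulated energy method of Duerinckx \cite{Du} and Serfaty \cite{Se} was extended to Yudovich solutions by Rosenzweig \cite{Ro}, whose theorem is the closest predecessor of Corollary \ref{mfl}. That method requires the initial energies to converge. The relative entropy method of Jabin and Wang \cite{JW} applies to random data. Several of these works allow vortices of both signs or more singular kernels, whereas our proof uses both the positivity and the logarithmic singularity.

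\subsubsection{Uniqueness}

Classical weak-strong uniqueness for the Euler equations rests on the energy inequality \cite{Wi}, which is not assumed in Corollary \ref{onesided}. Without a one-sided bound, uniqueness can fail for vorticities in $L^p$ with $p>1$ close to $1$ \cite{BCK}.

\subsubsection{The method}

We cut off the interaction at a scale $\ell_t$ that grows in time. By positivity and the symmetrization of Delort and Schochet, the effect of all interactions below this scale is controlled by $D_{\ell_t}$. The remaining interactions generate a smooth area preserving flow, along which we transport test functions backwards. If $\ell_t$ grows faster than this flow distorts, the errors made at earlier times are summable and the estimate closes.

Symmetrization was used to control the mass of vorticity in small regions by Marchioro and Pulvirenti \cite{MP}. Evolving a class of test functions with a varying scale is an idea of Kiselev and Nazarov \cite{KN}, in the context of drift-diffusion equations. The proof of Theorem \ref{curves}(2) is different: it combines the cancellations used in \cite{JW} with a stopping time.

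\section{General results on weak solutions}

In Sections 2--4 we use the point vortex setup. The letters $c$ and $C$ denote positive constants depending only on $(X,\omega_X,G)$, and $\ell\in\,]0,1]$. Set
\[
[\psi]_\ell:=|\nabla\psi|+\ell|\nabla^2\psi|,\qquad \|v\|_\ell:=\|v\|_\infty+\|\nabla v\|_\infty+\ell\|\nabla^2v\|_\infty
\]
for a function $\psi$ and a vector field $v$. Note that $[\psi]_\ell$ is a function on $X$.

\subsection{Preliminaries}

\subsubsection{The truncated kernel}

In a holomorphic coordinate, $G(z,w)-\log|z-w|^2$ is smooth. Hence $q:=e^G$ is smooth on $X^2$, has bounded Hessian and satisfies $c_0d^2\le q\le Cd^2$ for some $c_0>0$, where $d=d(x,y)$. Also, $|\nabla^jG|\le C_jd^{-j}$ for $j\ge1$. Fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $[0,c_0/2]$ and to $1$ on $[c_0,\infty[$. Put
\[
K_\ell:=\chi(q/\ell^2)K,\qquad K_\ell\mu:=\int K_\ell(\cdot,y)\,d\mu(y).
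\]
Then $K_\ell=K$ when $d\ge\ell$ and $K_\ell=0$ when $d\le c\ell$. The field $K_\ell(\cdot,y)$ is $J\nabla$ of a function of $G(\cdot,y)$, so it is divergence free. With derivatives taken in either variable,
\begin{equation}\label{kbounds}
|\nabla^jK_\ell|\le C_j(d+\ell)^{-1-j},\qquad j\ge0.
\end{equation}

\begin{lem}\label{kernel}
For a test function $\psi$ the kernel $H_\psi$ is bounded. For $\mu\in\mathcal P(X)$,
\[
\iint H_\psi\,d\mu\,d\mu=\int\nabla\psi\cdot K_\ell\mu\,d\mu+R_\ell(\psi,\mu),
\]
where
\begin{equation}\label{rem}
|R_\ell(\psi,\mu)|\le C\ell D_\ell(\mu)\int\sup_{B(x,\ell)}[\psi]_\ell\,d\mu(x).
\end{equation}
\end{lem}

\begin{proof}
The function $-2H_\psi$ is the derivative of $G$ along the field $\xi:=J\nabla\psi$, acting on both variables. Near the diagonal it therefore equals, in a holomorphic coordinate,
\[
2\operatorname{Re}\frac{\xi(z)-\xi(w)}{z-w}+O(|\xi(z)|+|\xi(w)|).
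\]
Integrating along a minimizing geodesic gives
\[
|H_\psi(x,y)|\le C\sup_{B(x,d(x,y))}(|\nabla\psi|+|\nabla^2\psi|).
\]
Away from the diagonal this bound is obvious. By the symmetry of $q$, the remainder is $\iint(1-\chi(q/\ell^2))H_\psi\,d\mu\,d\mu$. For fixed $x$ the integrand is supported in $B(x,\ell)$, which has mass at most $\ell^2D_\ell(\mu)$, and is bounded by $C\ell^{-1}\sup_{B(x,\ell)}[\psi]_\ell$.
\end{proof}

\subsubsection{Densities at a given scale}

\begin{lem}\label{dens}
Let $\mu,\mu'\in\mathcal P(X)$.
\begin{enumerate}
\item There is a constant $C_0$ such that $D_r(\mu)\le C_0\big(D_\ell(\mu')+r^{-3}W(\mu,\mu')\big)$ for $\ell\le r\le1$.
\item If $D_\ell(\mu)\le M$, with $M\ge1$, then $\int(d(x,y)+\ell)^{-j}d\mu(y)$ is at most $CM$, $CM\log(e/\ell)$ and $CM/\ell$ for $j=1,2,3$, respectively. In particular, $\|K_\ell\mu\|_\ell\le CM\log(e/\ell)$.
\item If $\varphi>0$ and $|\nabla\varphi|\le\varphi/\ell$, then $e^{-1}\varphi(x)\le\varphi\le e\varphi(x)$ on $B(x,\ell)$, and $\langle\varphi,\mu\rangle\le CD_\ell(\mu)\int\varphi\,dV$.
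\end{enumerate}
\end{lem}

\begin{proof}
For (1), test $\mu-\mu'$ against a $1$-Lipschitz function with values in $[0,r]$, equal to $r$ on $B(x,r)$ and supported in $B(x,2r)$. Then cover $B(x,2r)$ by $C(r/\ell)^2$ balls of radius $\ell$. For (2), sum over dyadic annuli up to radius $1$, using (1) with $\mu'=\mu$; the region $d>1$ contributes at most $1$. For (3), the first claim holds since $\log\varphi$ is $\ell^{-1}$-Lipschitz. It gives $\varphi(x)\le C\ell^{-2}\int_{B(x,\ell)}\varphi\,dV$, and Fubini's theorem gives the second claim.
\end{proof}

\subsubsection{Weights and smoothing}

For $r\in\,]0,1]$ let $\varphi^{x,r}:=(1+c\,q(x,\cdot)/r^2)^{-2}$. Since $|\nabla q|^2\le Cq$ and $|\nabla^2q|\le C$, we can fix $c$ so small that
\begin{equation}\label{weight}
[\varphi^{x,r}]_r\le\varphi^{x,r}/r,\qquad \int\varphi^{x,r}dV\le Cr^2,\qquad \varphi^{x,r}\ge1/C\ \text{ on }B(x,2r).
\end{equation}

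The \emph{smoothing at scale $\ell$} of a bounded Lipschitz function $\psi$ is its average $\tilde\psi(x)$ against the kernel $1-\chi(q(x,y)/\ell^2)$, normalized to have integral one in $y$. It is a test function supported within distance $\ell$ of the support of $\psi$, and
\begin{equation}\label{smooth}
\|\tilde\psi\|_\infty\le\|\psi\|_\infty,\qquad|\tilde\psi-\psi|\le\ell\|\nabla\psi\|_\infty,\qquad[\tilde\psi]_\ell\le C\|\nabla\psi\|_\infty.
\end{equation}

\subsection{Transport with a growing scale}

Let $\mu_s$ be a weak solution on $[0,t]$ and let $\ell_s\in\,]0,1]$ be an increasing $C^1$ function. Put
\[
a_s:=\dot\ell_s/\ell_s,\qquad v_s:=K_{\ell_s}\mu_s.
\]
By \eqref{kbounds}, $v_s$ and its spatial derivatives are bounded and depend continuously on $s$ in the uniform norm. Let $\Phi_{s,t}$ be the area preserving flow of $v$ from time $s$ to time $t$. For a test function $\psi$ write $\psi_s:=\psi\circ\Phi_{s,t}$, so that $\partial_s\psi_s+v_s\cdot\nabla\psi_s=0$ and $\psi_t=\psi$. By subdividing the time interval, \eqref{weak} extends to such time-dependent test functions. Lemma \ref{kernel} then gives, for almost every $s$,
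\begin{equation}\label{duhamel}
\frac d{ds}\langle\psi_s,\mu_s\rangle=R_{\ell_s}(\psi_s,\mu_s).
\end{equation}
We will repeatedly use that, for $\beta>0$,
\begin{equation}\label{sum}
\int_0^ta_s(\ell_s/\ell_t)^\beta\,ds\le1/\beta.
\end{equation}

\begin{prop}\label{key}
There are $\varepsilon_0>0$ and $C_1\ge1$, depending only on $(X,\omega_X,G)$, with the following property. Assume that $D_{\ell_0}(\mu_0)\le M$ and
\begin{equation}\label{hyp}
\|v_s\|_{\ell_s}+D_{\ell_s}(\mu_s)\le\varepsilon_0a_s\qquad\text{for }0\le s<t.
\end{equation}
Let $\psi$ be a test function and let $\varphi=\varphi^{x,r}$ with $r\in[\ell_t,1]$. Then, for $s\in[0,t]$:
\begin{enumerate}
\item $[\psi_s]_{\ell_s}\le(\ell_t/\ell_s)^{1/2}\,[\psi]_{\ell_t}\circ\Phi_{s,t}$.
\item $|\nabla\varphi_s|\le\varphi_s/\ell_s$ and $\langle\varphi_s,\mu_s\rangle\le CMr^2$. In particular, $D_{\ell_t}(\mu_t)\le C_1M$.
\item The quantity $|\langle\psi,\mu_t\rangle-\langle\psi_0,\mu_0\rangle|$ is at most $CMr^2\ell_t$ if $[\psi]_{\ell_t}\le\varphi$, and at most $C\ell_t$ if $[\psi]_{\ell_t}\le1$.
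\end{enumerate}
\end{prop}

\begin{proof}
Differentiate the transport equation once and twice. Along a trajectory of $v$ we get
\[
\Big|\frac d{ds}|\nabla\psi_s|\Big|\le|\nabla v_s||\nabla\psi_s|,\qquad
\Big|\frac d{ds}|\nabla^2\psi_s|\Big|\le2|\nabla v_s||\nabla^2\psi_s|+\big(|\nabla^2v_s|+C|v_s|\big)|\nabla\psi_s|,
\]
where the term $C|v_s|$ comes from the curvature. Since $\ell_s$ is increasing and at most $1$,
\[
\frac d{ds}[\psi_s]_{\ell_s}\ge-C\|v_s\|_{\ell_s}[\psi_s]_{\ell_s}\ge-\frac{a_s}2[\psi_s]_{\ell_s}
\]
if $\varepsilon_0$ is small. Integrating from $s$ to $t$ proves (1).

By \eqref{weight} we have $[\varphi]_{\ell_t}\le\varphi/\ell_t$. Hence (1) gives
\[
[\varphi_s]_{\ell_s}\le(\ell_s\ell_t)^{-1/2}\varphi_s\le\varphi_s/\ell_s.
\]
By Lemma \ref{dens}(3), $\varphi_s\le e\varphi_s(y)$ on every ball $B(y,\ell_s)$. Thus \eqref{rem}, \eqref{duhamel} and \eqref{hyp} yield
\[
\Big|\frac d{ds}\langle\varphi_s,\mu_s\rangle\Big|\le C\varepsilon_0a_s(\ell_s/\ell_t)^{1/2}\langle\varphi_s,\mu_s\rangle.
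\]
For $\varepsilon_0$ small, \eqref{sum} now shows that $\langle\varphi_s,\mu_s\rangle\le2\langle\varphi_0,\mu_0\rangle$. By Lemma \ref{dens}(3) and preservation of area,
\[
\langle\varphi_0,\mu_0\rangle\le CM\int\varphi_0\,dV=CM\int\varphi\,dV\le CMr^2.
\]
Taking $s=t$ and $r=\ell_t$ gives the bound on $D_{\ell_t}(\mu_t)$, which proves (2).

Finally, assume that $[\psi]_{\ell_t}\le\varphi$. By (1) and \eqref{rem},
\[
|R_{\ell_s}(\psi_s,\mu_s)|\le Ca_s(\ell_s\ell_t)^{1/2}\langle\varphi_s,\mu_s\rangle.
\]
Integrating, and using (2) and \eqref{sum}, gives the first bound in (3). The second one follows in the same way with $\varphi$ replaced by $1$.
\end{proof}

\section{Bounded vorticity}

\subsection{Proof of Theorem \ref{main}}

Define $\ell_t$ by $\log(e/\ell_t)=e^{-\Lambda Mt}\log(e/\ell)$. Then
\[
\ell_0=\ell,\qquad a_t=\Lambda M\log(e/\ell_t),\qquad\lambda_t\le\ell_t\le e\lambda_t.
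\]
Both assertions are trivial when $\ell_t>1$. We may therefore assume that $\ell_T\le1$ and prove them with $\ell_t$ in place of $\lambda_t$. The constants $C$ below do not depend on $\Lambda$.

\emph{The density bound.} Put $A:=C_0(C_1+1)$. Let $t_*\in[0,T]$ be maximal with the property that $D_{\ell_s}(\mu_s)\le AM$ for all $s<t_*$. For such $s$, Lemma \ref{dens}(2) gives
\[
\|v_s\|_{\ell_s}+D_{\ell_s}(\mu_s)\le CM\log(e/\ell_s)=Ca_s/\Lambda.
\]
So \eqref{hyp} holds if $\Lambda$ is large, and Proposition \ref{key} gives
\begin{equation}\label{improved}
D_{\ell_t}(\mu_t)\le C_1M\qquad\text{for }t\le t_*.
\end{equation}
If $t_*<T$, then Lemma \ref{dens}(1) and weak continuity show that $D_{\ell_t}(\mu_t)\le C_0(C_1M+o(1))$ as $t$ decreases to $t_*$. This contradicts maximality. Hence \eqref{hyp} and \eqref{improved} hold up to time $T$.

\emph{Stability.} The bound \eqref{improved} also applies to $\mu'$. Set
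\[
v'_s:=K_{\ell_s}\mu'_s,\qquad w:=\sup_{s\le T}W(\mu_s,\mu_s')/\ell_s<\infty.
\]
Fix $t$ and a function admissible in the definition of $W$. Let $\psi$ be its smoothing at scale $\ell_t$; this changes the pairing with $\mu_t-\mu'_t$ by at most $2\ell_t$. Transport $\psi$ backwards along $v$. By Proposition \ref{key}(1), $|\psi_s|\le1$ and $[\psi_s]_{\ell_s}\le C(\ell_t/\ell_s)^{1/2}$. Together with Proposition \ref{key}(3), this gives
\begin{equation}\label{two}
|\langle\psi_0,\mu_0-\mu_0'\rangle|+|\langle\psi,\mu_t\rangle-\langle\psi_0,\mu_0\rangle|\le C\ell_t.
\end{equation}
For the second solution, Lemma \ref{kernel} yields
\[
\frac d{ds}\langle\psi_s,\mu'_s\rangle=R_{\ell_s}(\psi_s,\mu_s')+\int\nabla\psi_s\cdot(v_s'-v_s)\,d\mu_s'.
\]
The first term is bounded by $CM(\ell_s\ell_t)^{1/2}$. The second one equals $\langle h,\mu_s'-\mu_s\rangle$, where
\[
h(y):=\int\nabla\psi_s(x)\cdot K_{\ell_s}(x,y)\,d\mu_s'(x).
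\]
By \eqref{kbounds} and Lemma \ref{dens}(2),
\[
|h|+|\nabla h|\le CM\log(e/\ell_s)(\ell_t/\ell_s)^{1/2}.
\]
It follows that
\[
\Big|\frac d{ds}\langle\psi_s,\mu'_s\rangle\Big|\le C\Lambda^{-1}(1+w)\,a_s(\ell_s\ell_t)^{1/2}.
\]
Integrate using \eqref{sum}, add \eqref{two} and take the supremum over the test function and over $t$. The result is $w\le C+C\Lambda^{-1}(1+w)$. If $\Lambda\ge2C$, then $w\le2C+1$. \qed

\subsection{Proof of Corollary \ref{mfl}}

We have $D_\ell(\rho_0dV)\le CM$ for every $\ell$. Letting $\ell\to0$ in Theorem \ref{main} shows that there is at most one weak solution with this initial value. By Lemma \ref{dens}(1),
\begin{equation}\label{third}
W(\mu_0,\rho_0dV)\le\ell^3\quad\Longrightarrow\quad D_\ell(\mu_0)\le CM.
\end{equation}

For existence, take point vortex solutions whose initial measures converge to $\rho_0dV$. By \eqref{third} and Theorem \ref{main} they form a Cauchy sequence, locally uniformly in time. By Lemma \ref{dens}(1), the limit satisfies $D_r\le CM$ for all $r\le1$, so it has bounded density. The kernel $H_\psi$ is bounded and continuous off the diagonal, and the diagonal is a null set for the limiting product measure. Hence \eqref{weak} passes to the limit.

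Finally, \eqref{holder} is trivial if $W(\mu_0,\rho_0dV)>1$, and follows from uniqueness if this distance vanishes. Otherwise apply Theorem \ref{main} with $\ell^3=W(\mu_0,\rho_0dV)$, using \eqref{third}. \qed

\subsection{Proof of Corollary \ref{onesided}}

Choose the representative of $v$ which is weakly continuous in $L^2$, and assume that $A>0$. The mean of $v$ is constant, so after a Galilean transformation it vanishes. Take $\theta=dV$. Then $\mu_t:=(1+A^{-1}\operatorname{curl}v_t)\,dV$ is a weakly continuous curve of probability measures, and
\[
v_t=\frac A{4\pi}\int K(\cdot,y)\,d\mu_t(y).
\]
Since $v_t\in L^2$, the measure $\mu_t$ has no atoms.

Testing the Euler equations with $J\nabla\psi$ gives $A\frac d{dt}\langle\psi,\mu_t\rangle=Q_\psi(v_t)$, where $Q_\psi$ is a continuous quadratic form on $L^2$. For smooth $v$,
\[
Q_\psi(v)=\int(v\cdot\nabla\psi)\operatorname{curl}v\,dV=\frac{A^2}{4\pi}\iint H_\psi\,d\mu\,d\mu.
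\]
As in \cite{De,Sc1}, the equality of the outer terms extends to $v_t$ by mollification, because $\mu_t$ has no atoms. After rescaling time by $A/4\pi$, the curve $\mu_t$ is thus a weak solution, and Corollary \ref{mfl} applies. \qed

\section{The microscopic scale}

In this section the constants may also depend on $\alpha$. For a difference $\nu=\mu-\rho\,dV$ of probability measures, let $\Delta_\ell(\nu)$ be the smallest number $\Delta$ such that
\[
W(\mu,\rho\,dV)\le\Delta\ell^\alpha\qquad\text{and}\qquad|\langle\psi,\nu\rangle|\le\Delta r^2(\ell/r)^\alpha
\]
for all $r\in[\ell,1]$ and all $\psi$ as in \eqref{locallaw}. A bound on $\Delta_\ell$ removes the logarithm in Lemma \ref{dens}(2).

\begin{lem}\label{nolog}
Assume that $\rho+|\nabla\rho|\le M$ and $\Delta_\ell(\mu-\rho\,dV)\le AM$, where $A,M\ge1$. Put $b:=\int K(\cdot,y)\rho(y)dV(y)$. Then
\[
D_\ell(\mu)+\|K_\ell\mu\|_\ell\le CAM,\qquad\|K_\ell\mu-b\|_\infty\le CAM\ell^\alpha.
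\]
\end{lem}

\begin{proof}
Taking $r=\ell$ bounds the mass of every ball of radius $\ell/2$ by $CAM\ell^2$. Hence $D_\ell(\mu)\le CAM$. Lemma \ref{dens}(2) then bounds $K_\ell\mu$ and $\ell\nabla^2K_\ell\mu$ by $CAM$.

Next fix $x$ and $j\in\{0,1\}$. Decompose $y\mapsto\nabla^j_xK_\ell(x,y)$ by a dyadic partition of unity in $d(x,y)$. For each $r=2^i\ell\in[\ell,1]$ there is one piece supported in $B(x,r)$, of size $Cr^{-1-j}$ and with Lipschitz constant $Cr^{-2-j}$. The remaining piece has size and Lipschitz constant at most $C$. Therefore
\[
|\nabla^jK_\ell\nu|\le CAM\Big(\ell^\alpha+\sum_rr^{1-j}(\ell/r)^\alpha\Big).
\]
Since $0<\alpha<1$, this is at most $CAM\ell^\alpha$ for $j=0$ and at most $CAM$ for $j=1$.

It remains to consider $K_\ell(\rho\,dV)$. Clearly it differs from $b$ by at most $CM\ell$. To bound its gradient at $x$, cut off $\rho$ in a coordinate disc of fixed size around $x$. The part of $\rho$ away from $x$ contributes $O(1)$. In the disc, let $\partial$ be a real coordinate derivative. Since $(\partial_z+\partial_w)G(z,w)$ is smooth,
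\[
\partial_zK_\ell(z,w)=-\partial_wK_\ell(z,w)+O\big((d+\ell)^{-1}\big).
\]
An integration by parts in $w$ now gives $|\nabla K_\ell(\rho\,dV)|\le CM$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}

We may assume that $\ell_T\le1$. Put $\nu_t:=\mu_t-\rho_tdV$ and $\Delta(t):=\Delta_{\ell_t}(\nu_t)$. Here $a_s=\Lambda M$, and the assumption on $W_\infty$ gives $D_\ell(\mu_0)\le CM$. We claim that there is a constant $C_2$ such that, for any $A\ge1$ and any $\Lambda$ sufficiently large in terms of $A$,
\begin{equation}\label{boot}
\Delta(s)\le AM\ \text{ for all }s<t\quad\Longrightarrow\quad\Delta(t)\le C_2M.
\end{equation}

Assume the left hand side. By Lemma \ref{nolog}, condition \eqref{hyp} holds once $\Lambda\ge CA$, so Proposition \ref{key} applies. Let $b_s$ be the velocity field of $\rho_s$. For any test function $\psi$,
\begin{equation}\label{three}
\langle\psi,\nu_t\rangle=\langle\psi_0,\nu_0\rangle+\big(\langle\psi,\mu_t\rangle-\langle\psi_0,\mu_0\rangle\big)+\int_0^t\!\!\int\rho_s(v_s-b_s)\cdot\nabla\psi_s\,dV\,ds.
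\end{equation}

First take a function as in \eqref{locallaw}, supported in $B(x,r)$, and let $\psi$ be its smoothing at scale $\ell_t$. By Proposition \ref{key}(2), $\mu_t(B(x,2r))\le CMr^2$. So the smoothing changes the pairing with $\nu_t$ by at most $CMr\ell_t$. Moreover, $[\psi]_{\ell_t}\le C\varphi/r$, where $\varphi=\varphi^{x,r}$. Using the initial coupling and Proposition \ref{key}(1),(2), we get
\[
|\langle\psi_0,\nu_0\rangle|\le\ell\int\sup_{B(y,\ell)}|\nabla\psi_0|\,\rho_0(y)\,dV(y)\le\frac{CM}r(\ell\,\ell_t)^{1/2}\int\varphi_0\,dV\le CMr\ell_t.
\]
The second term in \eqref{three} obeys the same bound, by Proposition \ref{key}(3). In the third term we integrate by parts, using that $v_s-b_s$ is divergence free. Since $\|\psi_s\|_{L^1}=\|\psi\|_{L^1}\le Cr^2$, Lemma \ref{nolog} bounds this term by
\[
CAM^2r^2\int_0^t\ell_s^\alpha\,ds\le CA\Lambda^{-1}Mr^2\ell_t^\alpha.
\]
If $\Lambda\ge A$, all these terms are at most $CMr^2(\ell_t/r)^\alpha$.

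Next let $\psi$ be the smoothing at scale $\ell_t$ of a function admissible for $W$. The smoothing error and the first two terms in \eqref{three} are at most $C\ell_t$. Since $\alpha>1/2$, the third term is at most
\[
CAM\int_0^t\ell_s^\alpha(\ell_t/\ell_s)^{1/2}\,ds\le CA\Lambda^{-1}\ell_t^\alpha.
\]
This proves \eqref{boot}.

Since $\ell_t$ increases and $\nu_t$ is continuous with respect to $W$, we have $\limsup_{t'\downarrow t}\Delta(t')\le\Delta(t)$. Take $A=C_2+1$. The maximality argument used for Theorem \ref{main} shows that $\Delta\le C_2M$ on $[0,T]$. The density bound then follows from Lemma \ref{nolog}. \qed

\section{Slater determinants on Riemann surfaces}

Let $n=1$ and $m:=\deg L$, and let $G$ be the Green function of $\theta/m$. The velocity field in \eqref{ema} is then
\[
b_t=m\int K(\cdot,y)\rho_t(y)\,dV(y).
\]
If $X$ has genus $g$ and $k$ is large, then $N=km+1-g$. From now on the constants may depend on all the fixed data, but not on $N$.

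\subsection{The Riemann sphere}

When $g=0$, the divisor of $\Psi$ in the variable $x_i$ is $\sum_{j\ne i}x_j$. Applying $dd^c$ in each variable therefore gives
\[
\log\|\Psi\|^2=\sum_{i<j}G(x_i,x_j)+\text{const}.
\]
So \eqref{flow} is the system \eqref{pv} with $m_i=1/N$, accelerated by the factor $N/k\to m$. Likewise, \eqref{ema} is the Euler equation accelerated by the factor $m$. Theorem \ref{curves}(1) thus follows from Corollary \ref{mfl}. By the law of large numbers, so does the case $g=0$ of Theorem \ref{curves}(2).

\subsection{The bosonization formula}

Let $g\ge1$. Denote by $\mathcal A$ the Abel--Jacobi map, by $\theta_0$ the Arakelov probability form and by $G_0$ its Green function. Write $\theta/m=\theta_0+dd^cf$, so that we may take $G(x,y)=G_0(x,y)-f(x)-f(y)$. The bosonization formula \cite{Fa,ABMNV} reads
\begin{equation}\label{bos}
\log\|\Psi\|^2=\sum_{i<j}G_0(x_i,x_j)+\gamma(\zeta)-km\sum_if(x_i)+\text{const},\qquad\zeta:=\sum_i\mathcal A(x_i)-c_k.
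\end{equation}
Here $c_k$ is a point of the Jacobian, and $\gamma=\log\|\vartheta\|^2$ for the Riemann theta function $\vartheta$. The function $\gamma$ is independent of $k$ and quasi-plurisubharmonic, so $\nabla\gamma\in L^{3/2}$. In terms of $G$, the right hand side of \eqref{bos} is
\[
\sum_{i<j}G(x_i,x_j)+\gamma(\zeta)-g\sum_if(x_i)+\text{const}.
\]

\subsection{Proof of Theorem \ref{curves}(2)}

Write $\mu_t:=\rho_tdV$ and $\phi_t:=\log\rho_t$, and set
\[
Z_t:=\sum_i\phi_0(x_i(0))-\sum_i\phi_t(x_i(t)).
\]
Since \eqref{flow} preserves $dV^{\otimes N}$, every measurable function $F\ge0$ on $X^N$ satisfies
\begin{equation}\label{liouville}
\E\big(e^{-Z_t}F(\boldsymbol x(t))\big)=\int F\,d\mu_t^{\otimes N}.
\end{equation}
As $\phi_t$ is transported by $b_t$, we have $-\dot Z_t=\sum_i\nabla\phi_t(x_i)\cdot(\dot x_i-b_t(x_i))$. Write this as $(U_t+V_t)(\boldsymbol x(t))$, where $V_t$ is the contribution of $\gamma(\zeta)$. We claim that, uniformly in $t\le T$ and for large $N$,
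\begin{equation}\label{static}
\int e^{c|U_t|}\,d\mu_t^{\otimes N}\le C,\qquad\int|V_t|\,d\mu_t^{\otimes N}\le CN^{-1/2}.
\end{equation}

To prove the first bound, put $\beta:=\nabla\phi_t\cdot b_t$. Since $b_t$ and $K(\cdot,x)$ are divergence free, $\langle\beta,\mu_t\rangle=0$ and $\int H_{\phi_t}(x,y)\,d\mu_t(y)=\beta(x)/2m$. Hence the bounded symmetric kernel
\[
P(x,y):=H_{\phi_t}(x,y)-\frac{\beta(x)+\beta(y)}{2m}
\]
has $\mu_t$-mean zero in each variable. Since $N-km=O(1)$, we have $U_t=k^{-1}\sum_{i,j}P(x_i,x_j)+O(1)$. By \cite[Theorem 4]{JW}, whose proof applies on any probability space, such a kernel satisfies
\[
\int\exp\Big(\pm\frac cN\sum_{i,j}P(x_i,x_j)\Big)d\mu_t^{\otimes N}\le C,
\]
with $c$ and $C$ depending only on $\sup|P|$. This gives the first bound.

For the second bound, note that $|V_t|\le Ck^{-1}|\nabla\gamma(\zeta)|\,|S|$, where $S:=\sum_id\mathcal A(J\nabla\phi_t)(x_i)$. Under $\mu_t^{\otimes N}$ the summands of $S$ are independent and bounded. Their mean is a multiple of $\int d\rho_t\wedge d\mathcal A=0$. Hence $\|S\|_{L^3}\le C\sqrt N$. By H\"older's inequality, it suffices to show that the law of $\zeta$ has uniformly bounded density.

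The Fourier coefficient of $\mathcal A_*\mu_t$ at a frequency $\xi\ne0$ is an oscillatory integral. The differential of its phase is the real part of a nonzero holomorphic one-form, which vanishes to order at most $2g-2$ at any point. By van der Corput's lemma \cite[Ch.~VIII, \S2.2]{St} and compactness in $\xi/|\xi|$, the coefficient is $O(|\xi|^{-1/(2g-1)})$. It also has modulus at most $1$. For large $N$ the $N$th powers of these coefficients are therefore uniformly summable. This proves \eqref{static}.

We now evaluate $U$ and $V$ along the trajectory. Let $\tau$ be the first time that $\int_0^t|V_s|\,ds=1$, with $\tau=T$ if there is none, and put $Y_t:=\int_0^{\min(t,\tau)}|U_s|\,ds$. Then $Z_t\le Y_t+1$ for $t\le\tau$. Combining the inequality $c|U|\le Z+e^{c|U|-Z}$ with \eqref{liouville} and \eqref{static} gives
\[
\E Y_t\le C\int_0^t(1+\E Y_s)\,ds.
\]
Thus $\E Y_T\le C$. For $R>0$, another application of \eqref{liouville} and \eqref{static} gives
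\[
\Prob(\tau<T,\ Y_T\le R)\le\E\int_0^T|V_s|\,1_{\{Z_s\le R+1\}}\,ds\le Ce^RN^{-1/2}.
\]
Hence $\Prob(Z_t>R+1)\le C/R+Ce^RN^{-1/2}$. Applying \eqref{liouville} once more, we obtain for any $\eta>0$
\[
\Prob\big(W(\delta_N(\boldsymbol x(t)),\mu_t)>\eta\big)\le\frac CR+Ce^RN^{-1/2}+e^{R+1}\mu_t^{\otimes N}\{W(\delta_N,\mu_t)>\eta\}.
\]
Let $N\to\infty$, using the law of large numbers, and then let $R\to\infty$. \qed

\section{Counterexamples}

\subsection{Trapping at the theta divisor}

Let $X=\C/\Z[i]$ with the flat form $\omega_X$, and let $\deg L=1$, so that $N=k$. In \eqref{bos} we may take $\mathcal A$ to be the identity and $G_0(x,y)=\gamma(x-y)$, where $\gamma$ is even and $dd^c\gamma=\delta_0-\omega_X$. The flow becomes
\begin{equation}\label{torus}
\dot x_i=\frac1N\sum_{j\ne i}J\nabla\gamma(x_i-x_j)+\frac1NJ\nabla\gamma(\zeta)-J\nabla f(x_i),\qquad
\dot\zeta=J\nabla\gamma(\zeta)-\sum_iJ\nabla f(x_i).
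\end{equation}
When $\zeta$ is close to $0$ it rotates rapidly around $0$. This pins the center of mass of the particles, at a negligible cost in energy.

\begin{lem}\label{trap}
There is a constant $C$ such that, if $Ce^{CT}|\zeta(0)|<1/N$, then $|\zeta(t)|<1/N$ on $[0,T]$. In that case put $y_i:=x_i-\zeta/N$ and $\nu_t:=\delta_N(\boldsymbol y(t))$. For every smooth $\psi$,
\begin{equation}\label{modified}
\frac d{dt}\langle\psi,\nu_t\rangle=\iint H_\psi\,d\nu_t\,d\nu_t+J\langle\nabla f,\nu_t\rangle\cdot\langle\nabla\psi,\nu_t\rangle+O(1/N).
\end{equation}
\end{lem}

\begin{proof}
Consider an initial time interval on which $|\zeta|<1/N$, and view $\zeta$ as a point of $\C$. The term $\nabla\gamma(\zeta)$ cancels in the equation for $y_i$:
\[
\dot y_i=\frac1N\sum_{j\ne i}J\nabla\gamma(y_i-y_j)-J\nabla f(x_i)+\frac1N\sum_jJ\nabla f(x_j).
\]
Since $|x_i-y_i|\le N^{-2}$, this gives \eqref{modified} on the interval. Applying it to the components of $\nabla f$ shows that $p:=\langle\nabla f,\nu_t\rangle$ satisfies $|p|+|\dot p|\le C$.

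By \eqref{torus}, $\dot\zeta=J(\nabla\gamma(\zeta)-Np)+O(|\zeta|)$. Hence $h:=\gamma(\zeta)-Np\cdot\zeta$ satisfies
\[
|\dot h|\le C(|\zeta|^{-1}+N)|\zeta|+N|\dot p||\zeta|\le C.
\]
As $h=\log|\zeta|^2+O(1)$, we get $|\zeta(t)|\le Ce^{Ct}|\zeta(0)|$. So $|\zeta|$ cannot reach $1/N$ on $[0,T]$.
\end{proof}

Now choose
\[
f=\varepsilon\sin(2\pi\operatorname{Re}x),\qquad\rho_0=1+\tfrac14\cos(2\pi\operatorname{Re}x)+\tfrac14\cos(2\pi\operatorname{Im}x),
\]
with $\varepsilon>0$ so small that $\theta=\omega_X+dd^cf>0$. Let $\mu_t=\rho_tdV$ be the corresponding solution of \eqref{ema}.

\begin{lem}\label{wrong}
Let $T>0$. No sequence of trajectories satisfying the hypothesis of Lemma \ref{trap}, with $N\to\infty$, has $\delta_N(\boldsymbol x(t))\to\mu_t$ for all $t\in[0,T]$.
\end{lem}

\begin{proof}
Otherwise $\nu_t\to\mu_t$ as well. Since $\mu_t$ has no atoms, we can pass to the limit in the integrated form of \eqref{modified}. Comparing with \eqref{weak} and using continuity in time gives
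\[
J\langle\nabla f,\mu_0\rangle\cdot\langle\nabla\psi,\mu_0\rangle=0
\]
for all $\psi$. But for $\psi=\sin(2\pi\operatorname{Im}x)$ the left hand side equals $\varepsilon\pi^2/16$.
\end{proof}

\subsubsection{Proof of Theorem \ref{counter}(1) when $Y$ is a point}

By Gamma-convergence there are configurations with $\delta_N\to\mu_0$ and $E^{(N)}\to E(\mu_0)$. Translate all the points by a common vector of length $O(1/N)$, chosen so that $\zeta=N^{-2}$. In \eqref{bos} the pair sum is unchanged, and the term involving $f$ changes by $O(N)$. Since $\gamma$ is bounded from above, the term $\gamma(\zeta)$ decreases by at most $O(\log N)$. The new configurations thus satisfy $\delta_N\to\mu_0$ and $\limsup E^{(N)}\le E(\mu_0)$. The lower bound in the Gamma-convergence gives $E^{(N)}\to E(\mu_0)$.

For any fixed $T$ the hypothesis of Lemma \ref{trap} holds when $N$ is large. By Corollary \ref{mfl}, $\mu_t$ is the only solution starting at $\mu_0$. So Lemma \ref{wrong} concludes the proof. \qed

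\begin{prop}\label{rare}
In this example, let the points $x_i(0)$ be independent with law $\mu_0$. There are $\eta,c>0$ such that, for large $N$,
\[
\Prob\Big(\sup_{t\le1}W(\delta_N(\boldsymbol x(t)),\mu_t)\ge\eta\Big)\ge cN^{-2}.
\]
\end{prop}

\begin{proof}
Take $T=1$. By Lemma \ref{wrong}, there is $\eta>0$ such that, for large $N$, every trajectory satisfying the hypothesis of Lemma \ref{trap} belongs to the event in question. That hypothesis says that $\zeta(0)$ lies in a disc of radius $c'/N$. The law of $\zeta(0)$ is a convolution with $\mu_0$, so its density is at least $\inf\rho_0=1/2$.
\end{proof}

\subsection{Fibered configurations}

Let $X=X_1\times X_2$, with product data, so that $N=N_1N_2$. Given $\boldsymbol p\in X_1^{N_1}$ and $\boldsymbol q_1,\dots,\boldsymbol q_{N_1}\in X_2^{N_2}$, all of finite energy, let $\boldsymbol x$ consist of the points $x_{ab}=(p_a,q_{ab})$.

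\begin{lem}\label{fiber}
We have $E^{(N)}(\boldsymbol x)=E^{(N_1)}(\boldsymbol p)+N_1^{-1}\sum_aE^{(N_2)}(\boldsymbol q_a)$. The flow \eqref{flow} preserves configurations of this form, and moves $\boldsymbol p$ and each $\boldsymbol q_a$ by the flows of the factors.
\end{lem}

\begin{proof}
In a tensor product basis, the evaluation matrix at $\boldsymbol x$ is the product of two matrices. One is block diagonal, with the evaluation matrices at the $\boldsymbol q_a$ as blocks. The other is the evaluation matrix at $\boldsymbol p$ tensored with the identity. Hence $\Psi(\boldsymbol x)=\pm\Psi_1(\boldsymbol p)^{N_2}\prod_a\Psi_2(\boldsymbol q_a)$, a factorization familiar from multivariate interpolation. This gives the formula for the energy.

Since $\Psi(\boldsymbol x)\ne0$, the sections vanishing at all the points other than $x_{ab}$ form a line. This line contains $\Psi$, viewed as a section in the variable $x_{ab}$. It also contains the tensor product of $\Psi_1(\boldsymbol p)$ and $\Psi_2(\boldsymbol q_a)$, viewed as sections in the variables $p_a$ and $q_{ab}$. Taking logarithmic gradients shows that the velocity of $x_{ab}$ is the pair formed by the velocities of $p_a$ and $q_{ab}$. The claim follows from uniqueness for ordinary differential equations.
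\end{proof}

A minimizer of $E^{(N)}$, called a Fekete configuration, is a fixed point of \eqref{flow}. If $\theta>0$, Fekete configurations satisfy $\delta_N\to\theta^n/\operatorname{vol}(L)$ \cite{BBW}, and $E^{(N)}\to0$ by Gamma-convergence.

\subsubsection{Proof of Theorem \ref{counter}(1) in general}

Let $X_1$ be the torus above, with the configurations $\boldsymbol p$ just constructed. Let $X_2=Y$ carry an ample line bundle with a positively curved metric, and let $\mu_Y$ be the normalized volume form of its curvature. Take all the $\boldsymbol q_a$ equal to one Fekete configuration.

The Monge--Amp\`ere potential of a measure $\mu\otimes\mu_Y$ is the pull-back of the potential of $\mu$. Consequently $E(\mu\otimes\mu_Y)=E(\mu)$, and a curve $\mu_t\otimes\mu_Y$ solves \eqref{ema} on $X$ only if $\mu_t$ solves it on $X_1$. By Lemma \ref{fiber}, the initial measures and energies converge to $\mu_0\otimes\mu_Y$ and its energy. The same lemma shows that every limit curve is the product of a limit curve on $X_1$ with $\mu_Y$. The assertion thus follows from the case when $Y$ is a point. \qed

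\subsubsection{Proof of Theorem \ref{counter}(2)}

Identify the two factors with the unit sphere in $\R^3$, with coordinates $z$ and $w$. Take $L=\mathcal O(1,1)$ and $\omega_X=\omega_1+\omega_2$, where the $\omega_i$ are round forms of area one. For small $\varepsilon>0$ put
\[
\theta=\omega_X+\varepsilon\,dd^cw_3,\qquad\rho_0=1+\varepsilon(F_1+F_2),\qquad F_1=z_1w_3,\quad F_2=z_2(3w_3^2-1).
\]
For each $z$, the measure $\sigma_z:=\rho_0(z,\cdot)\,\omega_2$ is a probability measure. Both its density and its potential depend only on $w_3$, so it is a stationary solution on the second factor.

Let $\boldsymbol p$ be a Fekete configuration on the first factor. Choose configurations $\boldsymbol q_a$ of distinct points such that $\max_aW(\delta_{N_2}(\boldsymbol q_a),\sigma_{p_a})\to0$. By the uniform estimate \eqref{holder}, the same convergence holds at every later time. Since $\boldsymbol p$ does not move and $\delta_{N_1}(\boldsymbol p)\to\omega_1$, Lemma \ref{fiber} gives $\delta_N(\boldsymbol x(t))\to\rho_0dV$ for all $t$.

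It remains to check that $\rho_0$ is not stationary. Its potential is $u=u_\varepsilon-\varepsilon w_3$, where $(\omega_X+dd^cu_\varepsilon)^2=\rho_0\,\omega_X^2$. On the product of two unit spheres, $F_1$ and $F_2$ are Laplace eigenfunctions with eigenvalues $4$ and $8$. By the implicit function theorem, for some constant $c>0$,
\[
u_\varepsilon=-c\varepsilon(F_1/4+F_2/8)+O(\varepsilon^2)\qquad\text{in }C^2,
\]
when $u_\varepsilon$ is normalized to have mean zero. The Poisson bracket $\{\rho_0,w_3\}$ vanishes, so
\[
\{\rho_0,u\}=\frac{c\varepsilon^2}8\{F_1,F_2\}+O(\varepsilon^3).
\]
Finally, $\{F_1,F_2\}$ is a nonzero multiple of $z_3w_3(3w_3^2-1)$. Thus $\{\rho_0,u\}$ does not vanish identically when $\varepsilon$ is small. \qed

\end{document}
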